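\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\vol}{{\rm vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Large solutions and rigidity for $n$-harmonic maps]{Large solutions and rigidity for $n$-harmonic maps into the $n$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

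\begin{abstract}
Brezis and Coron, and Jost, proved that every non-constant map from the boundary of a planar domain into $\mathbb{S}^2$ has at least two harmonic extensions. We extend this theorem to the conformally invariant energy $\int|du|^n$ of maps into $\Sn$, for every $n\ge3$. On any smooth bounded domain of $\R^n$ we prove: (i) that every non-constant boundary datum has at least two $n$-harmonic extensions, each minimizing the energy among maps of its degree, and: (ii) that it has infinitely many, unless the domain is a ball and the datum is a M\"obius map. The same holds on locally conformally flat manifolds with boundary, and for arbitrary Riemannian metrics when $n\le7$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}\label{subsection overview} This paper concerns the family $\{\Phi(k)\}_{k\in\Z}$ of minimization problems obtained by prescribing the boundary values and the degree of a sphere-valued map in the conformal dimension. We fix $n\ge3$, a smooth, compact, connected, oriented Riemannian $n$-manifold $(M,g)$ with non-empty boundary, and a smooth metric $h$ on $\Sn$ conformal to the round metric $h_0$. The main example is the closure of a bounded domain of $\R^n$, with $h=h_0$. Given $\vphi\in W^{1,n}(M;\Sn)$ we set
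\[
\X=\big\{u\in W^{1,n}(M;\Sn):u=\vphi\mbox{ on $\pa M$}\big\}\,,\qquad E(u)=\int_M|du|^n\,.
\]
(A Lipschitz map $\pa M\to\Sn$ omits a point, and so is always the trace of such a $\vphi$.) Defining the Jacobian $Ju$ by $u^*\vol_h=Ju\,\vol_g$, the degree of $u\in\X$ relative to $\vphi$ is
\[
\deg u=\frac1{\vol_h(\Sn)}\int_M(Ju-J\vphi)\,.
\]
This is an integer. Indeed, $u$ and $\vphi$ together define a $W^{1,n}$-map on the double of $M$, and smooth maps are dense among these; see \cite{SU83,BN95}. Our problems are
\begin{equation}\label{def Phi}
\Phi(k)=\inf\big\{E(u):u\in\X\,,\ \deg u=k\big\}\,,\qquad k\in\Z\,.
\end{equation}
Their minimizers are $n$-harmonic maps of class $C^{1,\alpha}_{\rm loc}$ in the interior $M^\circ$ of $M$ (Lemma \ref{lemma minimizers}). When $h=h_0$ they solve
\begin{equation}\label{PDE}
\left\{
\begin{aligned}
-{\rm div}\big(|du|^{n-2}\,du\big)&=|du|^n\,u&&\mbox{in $M^\circ$}\,,\\
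u&=\vphi&&\mbox{on $\pa M$}\,.
\end{aligned}\right.
\end{equation}
We are interested in the set of {\it attained degrees}
\[
\A=\big\{k\in\Z:\mbox{$\Phi(k)$ has a minimizer}\big\}\,,
\]
and begin by reviewing what is known about it.

\medskip

\noindent{\bf (1) The model problem:} The arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
|du|^n\ge n^{n/2}\,|Ju|\,.
\end{equation}
We call $u$ {\it positively conformal} if $|du|^n=n^{n/2}Ju$ a.e., and {\it negatively conformal} if $|du|^n=-n^{n/2}Ju$ a.e. Constants are the only maps with both properties. By \eqref{amgm}, a map $\Sn\to\Sn$ of degree $k$ has energy at least $\beta\,|k|$, where
\[
\beta=n^{n/2}\,\vol_h(\Sn)\,.
\]
This bound is the infimum. By Liouville's theorem \cite{Geh62,Res67}, it is achieved only by constants and M\"obius transformations.

\medskip

\noindent{\bf (2) The small solution:} The direct method provides a minimizer of $E$ in $\X$, so that $\A\ne\emptyset$. It does not apply to \eqref{def Phi}, because a minimizing sequence may lose degree at concentration points. This loss of compactness was described in all dimensions by Duzaar and Kuwert \cite{DK98}; see also \cite{GMS98}.

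\medskip

\noindent{\bf (3) Large solutions in dimension two:} Let $n=2$. On a disk, a constant datum has only the constant harmonic extension \cite{Lem78}. In response to a question of Giaquinta and Hildebrandt \cite{GH82}, Brezis and Coron \cite{BC83} and Jost \cite{Jos84} proved that
\begin{equation}\label{BCJ}
\mbox{{\it if $\vphi$ is not constant on $\pa M$, then $\A$ has at least two elements.}}
\end{equation}
They attach one bubble to the small solution at a cost strictly smaller than $\beta$. The set $\A$ was then described, in terms of holomorphic and antiholomorphic extensions of the datum, by Soyeur \cite{Soy89}, Qing \cite{Qin92} and Kuwert \cite{Kuw94}.

\medskip

\noindent{\bf (4) Higher dimensions:} Large solutions have been studied for other conformally invariant Dirichlet problems, such as $H$-systems \cite{MY96}, Yang--Mills connections \cite{IsM97} and biharmonic maps \cite{Ang07}. For maps $\mathbb{S}^3\to\mathbb{S}^2$, Rivi\`ere \cite{Riv98} showed that infinitely many homotopy classes contain minimizers of the $3$-energy. As far as we know, however, the validity of \eqref{BCJ} for $n\ge3$ has remained open, even on Euclidean balls.

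\subsection{Statements of the main results}\label{subsection statements} We address the following two questions.

\medskip

{\bf Question 1:} Does \eqref{BCJ} hold for $n\ge3$? More generally, when is $\A$ unbounded?

\medskip

{\bf Question 2:} Which domains and data have the fewest attained degrees?

\medskip

To state our results, we charge each missing unit of degree its cost in the model problem, and consider the relaxed problem
\begin{equation}\label{def Phi star}
\Phi^*(k)=\inf_{u\in\X}\E_k(u)\,,\qquad \E_k(u)=E(u)+\beta\,|k-\deg u|\,.
\end{equation}
We also set $a=n^{n/2}\int_MJ\vphi$, and introduce the assumption
\begin{equation}\label{H}
\mbox{{\it either $g$ is locally conformally flat, or $n\le7$.}}
\end{equation}
In particular, \eqref{H} holds for Euclidean domains of every dimension.

\begin{theorem}[Existence of minimizers of $\Phi$]\label{theorem existence}
Let $n\ge3$, and let $(M,g)$, $h$ and $\vphi$ be as above. Then:

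\medskip

\noindent{\bf (i):} for every $k\in\Z$ we have $\Phi(k)=\Phi^*(k)$, and $\Phi^*(k)$ has a minimizer; each minimizer $u$ of $\Phi^*(k)$ is a minimizer of $\Phi(\deg u)$;

\medskip

\noindent{\bf (ii):} if \eqref{H} holds, then the lower bound for $\Phi$ given by \eqref{amgm} is asymptotically exact:
\begin{equation}\label{asymptotics}
\lim_{k\to\pm\infty}\big(\Phi(k)-\beta\,|k|\big)=\pm\,a\,;
\end{equation}

\noindent{\bf (iii):} if \eqref{H} holds and $\X$ contains no positively conformal map, then there are infinitely many $k>0$ such that every minimizer of $\Phi^*(k)$ has degree $k$, and so $\sup\A=+\infty$. Likewise, if \eqref{H} holds and $\X$ contains no negatively conformal map, then $\inf\A=-\infty$.
\end{theorem}

We say that $\vphi$ is a {\it M\"obius datum} if it agrees on $\pa M$ with a conformal diffeomorphism of $M$ onto a closed spherical cap of $\Sn$. Such data exist only if $M$ is conformally a ball.

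\begin{theorem}[Rigidity of ``balls have the fewest minimizers'']\label{theorem rigidity}
Let $n\ge3$ and assume \eqref{H}. Then exactly {\bf one} of the following holds:

\medskip

\noindent{\bf (i):} $\vphi$ is constant on $\pa M$, and $\A$ has one element;

\medskip

\noindent{\bf (ii):} $M$ is conformally a ball, $\vphi$ is a M\"obius datum, and $\A$ consists of two consecutive integers;

\medskip

\noindent{\bf (iii):} $\vphi$ is neither constant on $\pa M$ nor a M\"obius datum, and $\A$ is infinite.

\medskip

\noindent Moreover, $\A$ is bounded from above if and only if $\X$ contains a positively conformal map $u_+$, and then $\max\A=\deg u_+$. It is bounded from below if and only if $\X$ contains a negatively conformal map $u_-$, and then $\min\A=\deg u_-$.
\end{theorem}

By Liouville's theorem, the Euclidean case reads as follows.

\begin{corollary}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded, connected open set with smooth boundary, and let $\vphi:\pa\Omega\to\Sn$ be Lipschitz and non-constant. Then \eqref{PDE} has at least two solutions in $W^{1,n}\cap C^1(\Omega;\Sn)$. It has infinitely many, with unbounded energies, except possibly when $\Omega$ is a ball and $\vphi$ is the restriction of a conformal diffeomorphism $\R^n\cup\{\infty\}\to\Sn$.
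\end{corollary}

\begin{remark}
Two points are left open. First, we do not identify the attained degrees. In particular we do not claim, as one can when $n=2$, that a degree adjacent to that of the small solution is attained. Second, we do not know whether \eqref{H} can be dropped. It is used only in Lemma \ref{lemma key}.
\end{remark}

\subsection{Strategy of proof}\label{subsection strategy} A bubble of scale $\mu$ has gradient of order $\mu/|x|^2$ at distance $|x|\gg\mu$ from its center. It thus meets a smooth background map at distance $\sqrt\mu$, where the two gradients are comparable. When $n=2$ the energy is quadratic, so the interaction is explicit and can be given the right sign. When $n\ge3$ one faces instead a nonlinear problem with no small parameter. We make no attempt to solve it.

\medskip

Our argument instead resembles one in the work of Maggi, Neumayer and Tomasetti \cite{MNT} on best Sobolev inequalities. They study a one-parameter family of critical problems, and use the complete solution of a model problem to relax each of them. The regular part of a generalized minimizer is then a true minimizer of {\it another problem in the same family}. In the proof of \cite[Theorem 1.2-(i)]{MNT}, concentration is not excluded at any given value of the parameter. Rather, non-existence on a whole range of values is shown to be contradictory, by sending the parameter to the end of that range.

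\medskip

Our parameter is the degree, and we send it to infinity. Consider the {\it conformal defect}
\begin{equation}\label{def D}
\D(u)=\int_M\big(|du|^n-n^{n/2}Ju\big)=E(u)-\beta\,\deg u-a\ \ge0\,,\qquad u\in\X\,.
\end{equation}
Its infimum $D(k)$ in degree $k$ is non-increasing in $k$, because concentrated bubbles of positive degree carry no defect. If $\A$ is bounded from above, then Theorem \ref{theorem existence}-(i) forces $D(k)$ to be constant for large $k$, and the constant to be the defect of an actual map. The core of the paper is the proof that, for {\it every} datum,
\begin{equation}\label{inf zero intro}
\inf_{u\in\X}\D(u)=0\,.
\end{equation}
Hence that map is conformal, and rigidity follows from Liouville's theorem.

\medskip

We prove \eqref{inf zero intro} with an {\it Ansatz} containing a large number of bubbles. In a stereographic chart of the target, we first fold a given map along $n$ families of hyperplanes, so that on most of the domain it is locally a similarity $x\mapsto Fx+b$. Where $\det F>0$ there is no defect. We almost fill the region where $\det F<0$ with small balls, and on each of them, say $\{|x|<r\}$, we make the replacement
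\begin{equation}\label{ansatz intro}
Fx+b\quad\longrightarrow\quad r^2\,\frac{Fx}{|x|^2}+b\,.
\end{equation}
The new map has the same boundary values and is positively conformal. As a map into $\Sn$ it is smooth across the pole. For a general metric $g$, \eqref{ansatz intro} creates an error of order $r^8$ when $n\ge5$. This has to be compared with the volume $r^n$ of the ball, which explains \eqref{H}.

\medskip

The ingredients have a history. For $n=2$, the semicontinuity behind \eqref{def Phi star} is found in \cite{BC83}, and Theorem \ref{theorem existence}-(i) is in substance contained in \cite{DK98,GMS98}. The growth of a minimal energy was used to find infinitely many attained classes in \cite{Riv98}, and by Lin and Yang \cite{LY04} for the Faddeev model. There the growth is sublinear, while here it is linear and the information lies in the constant term of \eqref{asymptotics}. Folding is a basic device in the theory of differential inclusions; see e.g. \cite{DMP08}. Inversions in the balls of a packing were used by Iwaniec and Martin \cite{IwM93} to show that Liouville's theorem fails in $W^{1,p}$ for $p<n/2$, and Yan \cite{Yan01} constructed weakly quasiregular maps with arbitrary affine boundary values. Our {\it Ansatz} is a finite, sphere-valued version of these constructions, in which the poles become bubbles.

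\subsection{Organization of the paper} Section \ref{section prelims} fixes notation and recalls some standard facts. Section \ref{section concentrations} develops the {\it Ansatz} and proves \eqref{inf zero intro}. Theorem \ref{theorem existence} is proved in section \ref{section existence}, and Theorem \ref{theorem rigidity} in section \ref{section rigidity}. Two auxiliary lemmas are proved in the appendices.

\section{Notation and preparations}\label{section prelims}

\subsection{Notation} We write $|U|$ for the $g$-volume of $U\subset M$. The letter $C$ denotes constants depending only on $n$ and $h$. The symbols ${\rm O}(\cdot)$ and ${\rm o}(\cdot)$ refer to the limit $r\to0^+$ with all other data fixed. For a linear map $F$ between oriented $n$-dimensional inner product spaces, $|F|$ is the Hilbert--Schmidt norm, and
\[
W(F)=|F|^n-n^{n/2}\det F\,.
\]
Thus $0\le W(F)\le2\,|F|^n$ and $\D(u)=\int_MW(du)$. Moreover, $W(F)=0$ if and only if $F$ is a non-negative multiple of an orientation-preserving isometry. If $\det F>0$ and the ratio of any two singular values of $F$ is at most $1+\e\le2$, then
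\begin{equation}\label{quadratic}
W(F)\le C\,\e^2\,|F|^n\,.
\end{equation}
Indeed, $W(F)$ is then a smooth, non-negative, $n$-homogeneous function of the singular values, which vanishes at $(1,\dots,1)$.

\medskip

Reversing the orientation of $M$ changes the signs of $Ju$, $\deg u$ and $a$, and exchanges the two kinds of conformal maps. It therefore suffices to prove our statements on the side $k\to+\infty$.

\subsection{Concentration and semicontinuity} The next lemma says that each unit of degree lost in a weak limit costs at least $\beta$.

\begin{lemma}\label{lemma lsc}
For every $k\in\Z$, $\E_k$ is sequentially lower semicontinuous on $\X$ with respect to weak convergence in $W^{1,n}(M;\R^{n+1})$.
\end{lemma}

\begin{proof}
The proof is given in appendix \ref{appendix lsc}.
\end{proof}

\subsection{Adapted coordinates}\label{subsection coordinates} For each $x_0\in M^\circ$ we fix positively oriented coordinates centered at $x_0$ in which
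\begin{equation}\label{coordinates}
g_{ij}=e^{2\omega}\,(\delta_{ij}+\gamma_{ij})\,,\qquad\omega(0)=0\,,\qquad|\gamma(x)|\le K\,|x|^2\,,
\end{equation}
for some $K=K(x_0)$. If $g$ is locally conformally flat we arrange that $\gamma=0$. Otherwise we use normal coordinates. We write $B_r=B_r(x_0)$ for the coordinate ball $\{|x|<r\}$, and $\nabla$ for derivatives in coordinates, measured in the Euclidean norm. We always take $r$ so small that the eigenvalues of $(g_{ij})$ lie in $[1/2,2]$ on $\ov B_r$.

\medskip

For small $r$, $\ov B_r(x_0)$ lies between the geodesic balls of center $x_0$ and radii $r/2$ and $2r$. Vitali's covering theorem thus applies in the following form. {\it Given an open set $U\subset M^\circ$, a function $r_0:U\to(0,\infty)$ and $\e>0$, there are finitely many disjoint sets $\ov B_{r_i}(x_i)\subset U$, with $r_i<r_0(x_i)$, which cover $U$ up to a set of volume less than $\e$.}

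\medskip

For each $y\in\Sn$, composing an inverse stereographic projection with a linear similarity, we find an orientation-preserving conformal diffeomorphism $\Pi_y:\R^n\cup\{\infty\}\to\Sn$ such that
\begin{equation}\label{chart}
\Pi_y(0)=y\,,\qquad\Pi_y^*h=\rho_y^2\,|dz|^2\,,\qquad\rho_y(0)=1\,,\qquad\rho_y(z)\le\frac C{1+|z|^2}\,.
\end{equation}

\subsection{Properties of minimizers}

\begin{lemma}\label{lemma minimizers}
A minimizer $u$ of $\Phi(k)$ is $n$-harmonic, and is of class $C^{1,\alpha}_{\rm loc}$ in $M^\circ$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Let $B\subset M^\circ$ be a ball with $\int_B|du|^n<\beta/2$. If $u'\in\X$ agrees with $u$ outside $B$ and $E(u')<E(u)$, then \eqref{amgm} gives
\[
\beta\,|\deg u'-\deg u|\le\int_B|du|^n+\int_B|du'|^n<\beta\,.
\]
Hence $\deg u'=k$, which is impossible. So $u$ locally minimizes $E$ with no constraint on the degree. A local minimizer of the $n$-energy from an $n$-dimensional domain into a closed manifold is $n$-harmonic and of class $C^{1,\alpha}_{\rm loc}$, with empty singular set; see \cite{HL87,Luc88}.
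\end{proof}

In particular, by considering the small solution, we see that $\X$ contains a map of class $C^1$ in $M^\circ$. The minimizers that saturate \eqref{amgm} are much more regular.

\begin{lemma}\label{lemma immersion}
If $u\in\X$ is positively or negatively conformal, then either $u$ is constant, or $u$ is a conformal immersion of $M$, smooth up to and including $\pa M$.
\end{lemma}

\begin{proof}
The proof is given in appendix \ref{appendix immersion}.
\end{proof}

\section{Interior concentrations}\label{section concentrations}

\subsection{The {\it Ansatz}}\label{subsection ansatz} All our competitors come from one gluing operation. Let $u\in\X$ be of class $C^1$ near $x_0\in M^\circ$. In the coordinates \eqref{coordinates}, set
\[
\Pi=\Pi_{u(x_0)}\,,\qquad v=\Pi^{-1}\circ u\,.
\]
For small $r$ we have $v\in C^1(\ov B_r;\R^n)$ and $v(0)=0$. Moreover, $\nabla v(0)$ is the matrix of $du(x_0)$ in positively oriented orthonormal bases. Given $\eta\in(0,1/2]$, let
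\[
B_r'=B_{(1-\eta)r}\,,\qquad N_r=B_r\setminus B_r'\,,
\]
and pick $\chi\in C_c^\infty(B_r;[0,1])$ with $\chi=1$ on $B_r'$ and $|\nabla\chi|\le2/(\eta\,r)$. Let $V$ be either a Lipschitz map $\ov B_r\to\R^n$, or an inversion $V(x)=\mu\,Qx/|x|^2$ with $\mu>0$ and $Q\in O(n)$. We define
\begin{equation}\label{ansatz}
u[V]=\Pi\big((1-\chi)\,v+\chi\,V\big)\quad\mbox{on $B_r$}\,,\qquad u[V]=u\quad\mbox{on $M\setminus B_r$}\,.
\end{equation}
If $V$ is an inversion, then $\Pi\circ V$ is a conformal diffeomorphism of $\R^n\cup\{\infty\}$ onto $\Sn$, and so is smooth at the origin. In both cases, therefore, $u[V]$ is Lipschitz on $\ov B_r$ and belongs to $\X$. If
\begin{equation}\label{matching}
|\nabla v|\le\Lambda\,,\qquad|\nabla V|\le\Lambda\,,\qquad|V-v|\le\Lambda\,\eta\,r\qquad\mbox{a.e. on $N_r$}\,,
\end{equation}
then the argument of $\Pi$ in \eqref{ansatz} has gradient at most $3\Lambda$ on $N_r$. By \eqref{chart}, we then have
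\begin{equation}\label{neck}
|d(u[V])|\le C\,\Lambda\quad\mbox{a.e. on $N_r$}\,,\qquad\mbox{while}\qquad|N_r|\le C\,\eta\,|B_r|\,.
\end{equation}

\subsection{The cost of a single concentration}

\begin{lemma}\label{lemma one bubble}
If $u\in\X$ is of class $C^1$ in $M^\circ$, then $\Phi(k)\le\E_k(u)$ for every $k\in\Z$.
\end{lemma}

\begin{proof}
Fix $x_0\in M^\circ$, and use \eqref{ansatz} with $\eta=1/2$ and $V(x)=r^2Qx/|x|^2$. Then \eqref{matching} holds with $\Lambda$ independent of $r$. So the energy of $u$ on $B_r$ and that of $u[V]$ on $N_r$ are both ${\rm O}(r^n)$.

On $B_r'$, the map $u[V]$ is a diffeomorphism onto $\Sn\setminus\Pi(\{|z|\le2r\})$. It is conformal for the Euclidean metric, and its Jacobian has the sign of $-\det Q$. By \eqref{coordinates} it satisfies $|d(u[V])|^n=(1+{\rm o}(1))\,n^{n/2}\,|J(u[V])|$ there. Therefore
\[
E(u[V])=E(u)+\beta+{\rm o}(1)\,,\qquad\deg u[V]=\deg u-\det Q+{\rm o}(1)\,.
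\]
Since degrees are integers, the last error vanishes for small $r$. We perform this operation at $|k-\deg u|$ distinct points, with the appropriate sign of $\det Q$, and let $r\to0^+$.
\end{proof}

\subsection{Folding} Given $L\ge1$ and $\eta\in(0,1/2]$, we call $x\in M^\circ$ an {\it $(L,\eta)$-similarity point} of $u$ if $u$ is of class $C^1$ near $x$ and
\begin{equation}\label{similarity point}
|du(x)-2L\,Q|\le\eta
\end{equation}
for a linear isometry $Q:T_xM\to T_{u(x)}\Sn$. Here $Q$ may have {\it either} orientation.

\begin{lemma}[Folding]\label{lemma folding}
Let $L\ge1$ and $\eta\in(0,1/2]$. Let $u\in\X$ be of class $C^1$ near $x_0\in M^\circ$, with $|du(x_0)|\le L$. Then for every sufficiently small $r$ there is $u_r\in\X$, equal to $u$ outside $B_r$, such that:

\medskip

\noindent{\bf (i):} $|du_r|\le C\,L$ a.e. on $B_r$;

\medskip

\noindent{\bf (ii):} there is an open set $G\subset B_r$ of $(L,\eta)$-similarity points of $u_r$ with $|B_r\setminus G|\le C\,\eta\,|B_r|$.
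\end{lemma}

\begin{proof}
By the singular value decomposition, there are orthonormal bases $\{e_i\}$ and $\{b_i\}$ of $\R^n$, and numbers $\sigma_i\in[0,L]$, such that $\nabla v(0)\,x=\sum_i\sigma_i\,(x\cdot e_i)\,b_i$. The numbers $2L-\sigma_i$ and $-2L-\sigma_i$ have opposite signs. Hence there is a continuous, $1$-periodic, piecewise affine function $z_i$ having only these two slopes, with $z_i(0)=0$ and thus $|z_i|\le3L$. We set $u_r=u[V]$, where
\[
V(x)=\nabla v(0)\,x+\eta\,r\sum_{i=1}^nz_i\Big(\frac{x\cdot e_i}{\eta\,r}\Big)\,b_i\,.
\]
In $B_r$, away from finitely many hyperplanes, $V$ is locally affine and
\[
\nabla V=2L\sum_{i=1}^n\pm\,b_i\otimes e_i\ \in\ 2L\,O(n)\,.
\]
For small $r$ we have $|\nabla v|\le2L$ and $|v-\nabla v(0)\,x|\le\eta\,r$ on $B_r$. So \eqref{matching} holds with $\Lambda=C\,L$, and (i) follows from \eqref{neck} and \eqref{chart}.

Let $G$ be $B_r'$ with these hyperplanes removed. On $G$ the map $u_r=\Pi\circ V$ is smooth. Since $|V|\le C\,L\,r$, \eqref{coordinates} and \eqref{chart} show that all the singular values of $du_r$ are $2L+{\rm o}(1)$, uniformly on $G$. This gives \eqref{similarity point} on $G$ for small $r$. The volume bound follows from \eqref{neck}.
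\end{proof}

\subsection{A key inequality} Near a similarity point, almost all of the defect can be removed, whatever the orientation.

\begin{lemma}[Key inequality]\label{lemma key}
Assume \eqref{H}, and let $x_0$ be an $(L,\eta)$-similarity point of $u\in\X$. Then for every sufficiently small $r$ there is $u_r\in\X$, equal to $u$ outside $B_r$, such that
\begin{equation}\label{key}
\int_{B_r}W(du_r)\le C\,L^n\,\eta\,|B_r|\,.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step one}: We define $u_r$. By \eqref{similarity point} there is $Q\in O(n)$ such that, for small $r$,
\[
|\nabla v-2L\,Q|\le2\,\eta\,,\qquad|v(x)-2L\,Qx|\le2\,\eta\,r\qquad\mbox{on $B_r$}\,.
\]
We set $\mu=2L\,r^2$ and $u_r=u[V]$, where
\[
V(x)=2L\,Qx\quad\mbox{if $\det Q=1$}\,,\qquad V(x)=\mu\,\frac{Qx}{|x|^2}\quad\mbox{if $\det Q=-1$}\,.
\]
In the second case, on $N_r$ we have
\[
|\nabla V|=\frac{\sqrt n\,\mu}{|x|^2}\le8\,\sqrt n\,L\,,\qquad|V(x)-2L\,Qx|=2L\,\frac{r^2-|x|^2}{|x|}\le8\,L\,\eta\,r\,.
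\]
So in both cases \eqref{matching} holds with $\Lambda=C\,L$, and \eqref{neck} gives
\[
\int_{N_r}W(du_r)\le C\,L^n\,\eta\,|B_r|\,.
\]
It remains to prove that
\begin{equation}\label{core}
\int_{B_r'}W(du_r)={\rm o}(r^n)\,.
\end{equation}

\noindent{\it Step two}: We prove \eqref{core}. The map $x\mapsto x/|x|^2$ reverses orientation. Hence, in both cases, $u_r=\Pi\circ V$ is orientation-preserving on $B_r'$, and conformal for the Euclidean metric. If $g$ is locally conformally flat, then $\gamma=0$ in \eqref{coordinates}, and $W(du_r)$ vanishes identically on $B_r'$.

Otherwise $n\le7$. By \eqref{coordinates}, the ratio of two singular values of $du_r(x)$, computed with respect to $g$ and $h$, is at most $1+C\,K\,|x|^2$. So \eqref{quadratic} gives
\[
W(du_r)\le C\,K^2\,|x|^4\,|du_r|^n\qquad\mbox{on $B_r'$}\,.
\]
If $\det Q=1$, then $|du_r|\le C\,L$, and the integral in \eqref{core} is ${\rm O}(r^{n+4})$. If $\det Q=-1$, then $|V|=\mu/|x|$, and \eqref{chart} gives $|du_r|\le C\,\mu/(\mu^2+|x|^2)$. Substituting $x=\mu\,z$, we find
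\[
\int_{B_r'}W(du_r)\le C\,K^2\,\mu^4\int_{\{|z|<1/(2Lr)\}}\frac{|z|^4\,dz}{(1+|z|^2)^n}=
\begin{cases}
{\rm O}(r^7)\,,&n=3\,,\\
{\rm O}(r^8\,|\log r|)\,,&n=4\,,\\
{\rm O}(r^8)\,,&n\ge5\,.
\end{cases}
\]
Since $n\le7$, this is ${\rm o}(r^n)$.
\end{proof}

\subsection{Removing the defect with many concentrations}

\begin{theorem}\label{theorem defect}
If \eqref{H} holds, then $\inf_\X\D=0$.
\end{theorem}

\begin{proof}
Let $u\in\X$ be of class $C^1$ in $M^\circ$, and let $\e>0$. Choose a non-empty open set $U$, with closure contained in $M^\circ$, such that $\int_{M\setminus U}W(du)<\e$. Set $L=1+\sup_U|du|$, and let $\eta\in(0,1/2]$.

\medskip

\noindent{\it Step one}: By Vitali's theorem we cover $U$, up to a set of volume $\eta\,|U|$, with finitely many disjoint closed balls contained in $U$, each small enough for Lemma \ref{lemma folding}. We apply that lemma in each ball. This gives $u'\in\X$, equal to $u$ outside $U$, and an open set $G\subset U$ of $(L,\eta)$-similarity points of $u'$, such that
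\[
|du'|\le C\,L\quad\mbox{a.e. on $U$}\,,\qquad|U\setminus G|\le C\,\eta\,|U|\,.
\]

\noindent{\it Step two}: We next cover $G$, up to a set of volume $\eta\,|U|$, with finitely many disjoint closed balls contained in $G$, each small enough for Lemma \ref{lemma key} applied to $u'$. Let $Z$ be their union, and let $u''\in\X$ be the map obtained by applying that lemma in each of them. Then $u''=u'$ outside $Z$, and $|U\setminus Z|\le C\,\eta\,|U|$. Summing \eqref{key} over the balls, we get
\[
\D(u'')=\int_{M\setminus U}W(du)+\int_{U\setminus Z}W(du')+\int_ZW(du'')\le\e+C\,L^n\,\eta\,|U|\,.
\]
As $U$ and $L$ do not depend on $\eta$, we conclude by letting first $\eta\to0^+$ and then $\e\to0^+$.
\end{proof}

\section{Existence of minimizers}\label{section existence}

\begin{proof}[Proof of Theorem \ref{theorem existence}]
{\it Step one}: We prove (i). A minimizing sequence for $\Phi^*(k)$ is bounded in $W^{1,n}(M;\R^{n+1})$, and $\X$ is sequentially weakly closed. By Lemma \ref{lemma lsc}, $\Phi^*(k)$ has a minimizer.

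Let $u$ be any such minimizer. Since $\E_k-E$ is constant on maps of a given degree, $u$ is a minimizer of $\Phi(\deg u)$. It is thus of class $C^1$ in $M^\circ$ by Lemma \ref{lemma minimizers}, and Lemma \ref{lemma one bubble} gives $\Phi(k)\le\E_k(u)=\Phi^*(k)$. The opposite inequality holds because $\E_k=E$ on maps of degree $k$.

\medskip

\noindent{\it Step two}: We prove (ii). Set
\[
D(k)=\Phi(k)-\beta\,k-a=\inf\big\{\D(u):u\in\X\,,\ \deg u=k\big\}\,.
\]
By \eqref{def D}, we have $\E_k(u)-\beta\,k-a=\D(u)+2\,\beta\,(\deg u-k)^+$ for every $u\in\X$. So step one gives
\begin{equation}\label{formula D}
D(k)=\min_{u\in\X}\Big\{\D(u)+2\,\beta\,(\deg u-k)^+\Big\}\,,
\end{equation}
and the minimizers in \eqref{formula D} are those of $\Phi^*(k)$. It follows that $D$ is non-negative and non-increasing, and that $D(k)\le\D(u)$ whenever $k\ge\deg u$. By Theorem \ref{theorem defect}, $D(k)\to0$ as $k\to+\infty$. This is \eqref{asymptotics}.

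\medskip

\noindent{\it Step three}: We prove (iii). If $\X$ contains no positively conformal map, then $\D>0$ on $\X$. Since the minimum in \eqref{formula D} is achieved, $D(k)>0$ for every $k$. A positive, non-increasing sequence tending to zero decreases strictly infinitely often. Hence there are infinitely many $k>0$ such that
\begin{equation}\label{drop}
D(k)<D(k-1)<2\,\beta\,.
\end{equation}
Fix such a $k$, and let $u$ be a minimizer of $\Phi^*(k)$. If $\deg u\ge k+1$, then \eqref{formula D} gives $D(k)\ge2\,\beta$. If $\deg u\le k-1$, it gives $D(k)=\D(u)\ge D(k-1)$. Both contradict \eqref{drop}. Therefore $\deg u=k$, and $k\in\A$ by (i).
\end{proof}

\section{Rigidity}\label{section rigidity} We first determine when a datum has more than one conformal extension.

\begin{lemma}\label{lemma two extensions}
Let $u$ and $u'$ be distinct elements of $\X$, each positively or negatively conformal. Then $u$ is a conformal diffeomorphism of $M$ onto a closed spherical cap, and $u'=\Psi\circ u$, where $\Psi$ is the M\"obius reflection across the boundary of the cap. In particular, $\X$ contains at most one positively conformal map.
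\end{lemma}

\begin{proof}
{\it Step one}: We show that $u$ and $u'$ differ by a reflection. An immersion of $M$ is not constant on $\pa M$. So, by Lemma \ref{lemma immersion}, if one of the two maps were constant, the other would be the same constant. Both are therefore conformal immersions.

By the classical Liouville theorem, near each point of $M^\circ$ we have $u'=\Psi\circ u$ for a unique M\"obius transformation $\Psi$ of $\Sn$. Since $M^\circ$ is connected, $\Psi$ does not depend on the point. It is not the identity, and it fixes every point of the immersed hypersurface $u(\pa M)$.

Represent $\Psi$ by a Lorentz transformation of $\R^{n+1,1}$ preserving the future light cone. Fixed points of $\Psi$ correspond to null eigenvectors with positive eigenvalues. Two non-parallel null vectors are not orthogonal, so the product of their eigenvalues is $1$. As there are at least three fixed points, all these eigenvalues equal $1$. The null vectors over $u(\pa M)$ span a Lorentzian subspace of codimension at most one, on which the transformation is thus the identity. Hence $\Psi$ is the reflection across a round $(n-1)$-sphere $\Sigma$, and $u(\pa M)\subset\Sigma$.

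\medskip

\noindent{\it Step two}: Define a map from the double of $M$ into $\Sn$ by using $u$ on one copy of $M$ and $\Psi\circ u$ on the other. Near a point of $\pa M$, $u$ is a diffeomorphism onto a one-sided neighborhood of a point of $\Sigma$, and $\Psi$ exchanges the two sides. So this map is a local homeomorphism. The double is compact and connected, and $\Sn$ is simply connected. The map is therefore a covering, and in fact a homeomorphism.

It follows that $u$ is an embedding, and that $u(M)$ is a compact $n$-dimensional submanifold of $\Sn$ with non-empty boundary contained in $\Sigma$. Thus $u(M)$ is one of the two closed caps bounded by $\Sigma$. The last assertion holds because $\Psi$ reverses orientation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem rigidity}]
{\it Step one}: We prove the final assertions of the theorem. If $\A$ is bounded from above, then $\X$ contains a positively conformal map by Theorem \ref{theorem existence}-(iii).

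Conversely, let $u_+\in\X$ be positively conformal. Then $\D(u_+)=0$, so that $\deg u_+\in\A$. If $k>\deg u_+$, then $D(k)=0$ by \eqref{formula D}. A minimizer of $\Phi(k)$ would then be a second positively conformal map in $\X$, against Lemma \ref{lemma two extensions}. Hence $\max\A=\deg u_+$. The statement on $u_-$ follows by reversing the orientation.

\medskip

\noindent{\it Step two}: If $\vphi$ is constant on $\pa M$, then the constant map serves as both $u_+$ and $u_-$, and $\A$ has one element.

If $\vphi$ is a M\"obius datum, consider the diffeomorphism onto the cap and its reflection across the boundary of the cap. These are, in some order, a positively and a negatively conformal map $u_\pm\in\X$. Their images are complementary caps, so that $\int_M(Ju_+-Ju_-)=\vol_h(\Sn)$. Hence $\deg u_+=\deg u_-+1$, and step one gives $\A=\{\deg u_-,\deg u_+\}$.

\medskip

\noindent{\it Step three}: Finally, suppose that $\A$ is finite. By step one, both $u_+$ and $u_-$ exist. If $u_+=u_-$, then this map is constant, and so is $\vphi$ on $\pa M$. If $u_+\ne u_-$, then $\vphi$ is a M\"obius datum by Lemma \ref{lemma two extensions}. For all other data, therefore, $\A$ is infinite.
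\end{proof}

\appendix

\section{Proof of Lemma \ref{lemma lsc}}\label{appendix lsc} We use the following theorem of Acerbi and Fusco \cite{AF84}. Let $U\subset\R^n$ be open and bounded, and let $f(x,y,\xi)$ be continuous, quasiconvex in $\xi$, and such that $0\le f\le c\,(1+|\xi|^n)$ for some constant $c$. Then $\int_Uf(x,u,\nabla u)\,dx$ is sequentially weakly lower semicontinuous on $W^{1,n}(U;\R^{n+1})$.

\begin{proof}[Proof of Lemma \ref{lemma lsc}]
Set $\D^\pm(u)=\int_M(|du|^n\mp n^{n/2}Ju)$. Then
\[
\E_k=\max\big\{\D^++\beta\,k+a\,,\ \D^--\beta\,k-a\big\}\qquad\mbox{on $\X$}\,,
\]
so it suffices to treat $\D^\pm$. Write $h=e^{2\psi}h_0$, extend $\psi$ to a bounded continuous function on $\R^{n+1}$, and set $\bar y=y/\max\{1,|y|\}$. By a partition of unity subordinate to positively oriented charts, $\D^\pm$ is a finite sum of integrals with integrands
\[
f(x,y,\xi)=\zeta(x)\,e^{n\psi(y)}\,\Big\{\big(g^{ij}(x)\,\xi_i\cdot\xi_j\big)^{n/2}\sqrt{\det g(x)}\mp n^{n/2}\det(\bar y,\xi_1,\dots,\xi_n)\Big\}\,,
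\]
where $\zeta\ge0$ and $y,\xi_1,\dots,\xi_n\in\R^{n+1}$. As a function of $\xi$, $f$ is the sum of a convex function and a linear combination of minors, and so is quasiconvex. It clearly has the required growth. It is non-negative because, after a linear change of variables making $g(x)$ the identity, Hadamard's inequality gives
\[
|\det(\bar y,\xi_1,\dots,\xi_n)|\le|\xi_1|\cdots|\xi_n|\le n^{-n/2}\,|\xi|^n\,.
\]
The theorem quoted above thus applies to each term of the sum.
\end{proof}

\section{Proof of Lemma \ref{lemma immersion}}\label{appendix immersion} We use Liouville's theorem in the following form. If $n\ge3$, a continuous $W^{1,n}_{\rm loc}$-map between smooth, connected, oriented Riemannian $n$-manifolds without boundary which satisfies $|du|^n=n^{n/2}Ju$ a.e. is either constant or a smooth conformal local diffeomorphism. See \cite{Geh62,Res67} for the Euclidean case, and \cite{LS14} and the references therein for the general one.

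\begin{proof}[Proof of Lemma \ref{lemma immersion}]
We may assume that $u$ is positively conformal and not constant. Since $\D(u)=0$, $u$ is a minimizer of $\Phi(\deg u)$, and so is continuous in $M^\circ$ by Lemma \ref{lemma minimizers}. It is thus a smooth conformal local diffeomorphism there, and $u^*h_0=f^{-2}g$ for a smooth function $f>0$ on $M^\circ$.

Let $P$ be the Schouten tensor of $g$. The Schouten tensor of $\hat g=f^{-2}g$ is
\[
P+\frac{\nabla^2f}f-\frac{|\nabla f|^2}{2\,f^2}\,g\,,
\]
where $\nabla$ now denotes the Levi-Civita connection of $g$. It equals $\hat g/2$, because $\hat g$ has constant curvature one. Setting $\kappa=(1+|\nabla f|^2)/(2f)$, we obtain
\[
\nabla^2f=\kappa\,g-f\,P\,,\qquad d\kappa=-P(\nabla f,\cdot)\,,
\]
where the second identity follows by differentiating $\kappa$ and using the first.

This is a closed linear first order system for $(f,df,\kappa)$, with coefficients that are smooth on $M$. Any two points of $M^\circ$ are joined in $M^\circ$ by a curve of uniformly bounded length. So $(f,df,\kappa)$ is bounded by Gronwall's inequality, and the system then bounds all of its derivatives. Hence $f$ and $\kappa$ extend smoothly to $M$. Since $2f\kappa\ge1$, we have $f>0$ on $M$, and $\hat g$ is a smooth metric on $M$.

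Finally, $u:(M^\circ,\hat g)\to(\Sn,h_0)$ is a local isometry. As an $\R^{n+1}$-valued map it has bounded differential and satisfies $\nabla^2_{\hat g}u=-u\,\hat g$. All its derivatives are therefore bounded, and $u$ extends smoothly to $M$, with $u^*h_0=\hat g$.
\end{proof}

\end{document}
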